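# Multiplicities in Jacquet modules of p-adic GL(n): uniform bounds and Littlewood–Richardson coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aizenbud and Gourevitch proved that the Jacquet functor from $GL_{n+k}$ to $GL_n\times GL_k$ is multiplicity free for $k\le 2$. They asked what happens for other Levi subgroups over a non-archimedean local field. We bound the multiplicities in terms of $k$ alone and prove multiplicity one for $k\le 8$. We also show that multiplicity one fails for maximal Levi subgroups in general: every Littlewood–Richardson coefficient occurs as a multiplicity.

## 1. Introduction

Let $F$ be a non-archimedean local field, $G_n=GL_n(F)$ and $\nu=|\det|$. Representations of $G_n$ are smooth, complex and of finite length. Write $\times$ for normalized parabolic induction, $X^a$ for the $a$-fold product, and $J$ for normalized Jacquet functors. Put
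$$m(n_1,\dots,n_t)=\sup\dim\operatorname{Hom}(J_{n_1,\dots,n_t}\pi,\ \sigma_1\otimes\dots\otimes\sigma_t)=\sup\dim\operatorname{Hom}(\pi,\ \sigma_1\times\dots\times\sigma_t),$$
where $\pi$ and $\sigma_i$ run over the irreducible representations of $G_{n_1+\dots+n_t}$ and $G_{n_i}$. The automorphism $g\mapsto{}^tg^{-1}$ shows that $m(n,k)=m(k,n)$.

### Previous results

Aizenbud and Gourevitch [AG] proved that $m(n,k)=1$ for $k\le2$. They explained that this range is optimal over finite fields, and left the other Levi subgroups over local fields open.

The strongest later result that I know is due to Kang–Kashiwara–Kim–Oh [KKKO], in the $p$-adic form of Lapid–Mínguez [LM2]. Call $\sigma$ *□-irreducible* if $\sigma\times\sigma$ is irreducible. For such $\sigma$ and any irreducible $\tau$, the socles of $\tau\times\sigma$ and $\sigma\times\tau$ are irreducible. This covers $k\le7$ (see Lemma 3.3). It does not cover $k=8$, because of Leclerc's example [Le].

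Dagar–Verma [DV] treat a special class of representations $\pi$. Repeated *composition factors* in products of two irreducible representations are known [LM3, §3], but these do not give lower bounds for Hom spaces.

### New results

Let $\beta_\rho(\sigma)$ be the multiplicity of the irreducible cuspidal representation $\rho$ in the cuspidal support of $\sigma$.

**Theorem A.** Let $\pi$ and $\tau$ be irreducible representations of $G_{n+k}$ and $G_n$.

1. There is a product $I$ of irreducible cuspidal representations and an injection
$$\operatorname{Hom}_{G_{n+k}}(\pi,\tau\times\Sigma)\hookrightarrow\operatorname{Hom}_{G_k}(I,\Sigma),$$
natural in the representation $\Sigma$ of $G_k$.
2. For irreducible $\sigma$, we have $\dim\operatorname{Hom}(\pi,\tau\times\sigma)\le\big(\prod_\rho\beta_\rho(\sigma)!\big)^{1/2}$. The dimension is at most $1$ if all $\beta_\rho(\sigma)\le2$.
3. $m(n,k)=1$ for all $n$ and all $k\le8$.
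4. $m(n,k_1,\dots,k_t)=1$ for all $n$ whenever $k_1+\dots+k_t\le3$.

For the second theorem, fix $r\ge1$. For $0\le j\le r$, let $w_j$ be the involution of $\{1,\dots,2r\}$ given by
$$w_j(i)=\begin{cases}i+j,& r-j<i\le r,\\ i-j,& r<i\le r+j,\\ i,&\text{otherwise.}\end{cases}$$
Write $[a,b]$ for the segment $\{\nu^a,\dots,\nu^b\}$ of characters of $G_1$, and omit empty segments. Let $Z(\mathfrak m)$ denote Zelevinsky's irreducible representation attached to a multisegment $\mathfrak m$. For a partition $\lambda$ with at most $r$ rows and an integer $k\ge\lambda_1$, let $\lambda'_1,\dots,\lambda'_k\ge 0$ be the column lengths. Define
$$\mathfrak m_j=\sum_{i=1}^{2r}[i,\ w_j(i)+r-1],\qquad \pi_{\lambda,k}=Z(\mathfrak m_{\lambda'_1}+\dots+\mathfrak m_{\lambda'_k}).$$
For fixed $k$, these are pairwise non-isomorphic irreducible representations of $G_{2r^2k}$.

**Theorem B.** There is an isomorphism of representations
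$$\pi_{\lambda,a}\times\pi_{\mu,b}\ \cong\ \bigoplus_\kappa\pi_{\kappa,a+b}^{\oplus c^\kappa_{\lambda\mu}},$$
where $\kappa$ runs over partitions with at most $r$ rows and $c^\kappa_{\lambda\mu}$ is the Littlewood–Richardson coefficient. Moreover, $V_\lambda\mapsto\pi_{\lambda,|\lambda|}$ extends to a fully faithful monoidal functor on polynomial representations of $GL_r(\mathbb C)$.

**Corollary C.** For $n\ge k$,
$$2^{\lfloor k/36\rfloor}\le m(n,k)\le\sqrt{k!}.$$
Thus multiplicities are bounded on a family of maximal Levi subgroups if and only if the size of the smaller block is bounded. Also, for $n\ge1$, the Jacquet functor from $G_{n+k}$ to $G_n\times G_1^{\,k}$ is multiplicity free if and only if $k\le3$.

I do not determine whether $m(n,k)=1$ when $9\le\min(n,k)\le35$.

The symmetric group action used for Theorem B is modelled on the imaginary Schur–Weyl duality of Kleshchev–Muth [KM] for quiver Hecke algebras of affine type. The representations $Z(\mathfrak m_j)$ appear in Tadić's work [Ta]. The case $r=2$, $\lambda=\mu=(1)$, $a=b=1$ is Leclerc's example. The functor $D_\tau$ in §3 is a quotient version of Chan's big derivative [Ch].

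## 2. Quoted results

We use Frobenius reciprocity, the geometric lemma [BZ], and Bernstein's second adjunction in the form
$$\operatorname{Hom}(Y\times X,\Pi)=\operatorname{Hom}(X\otimes Y,J\Pi).$$
We also use the following results. "Factor" means composition factor.

**(F1) Classification** [Ze]. The Grothendieck ring is the polynomial ring on the classes $[Z(\Delta)]$ of segments. Write $\mathfrak n\le\mathfrak m$ if $\mathfrak n$ is obtained from $\mathfrak m$ by repeatedly replacing two linked segments by their union and intersection. This operation never decreases the number of segments containing a given segment.

The factors of $\prod_{\Delta\in\mathfrak m}[Z(\Delta)]$ are exactly the $Z(\mathfrak n)$ with $\mathfrak n\le\mathfrak m$, and $Z(\mathfrak m)$ occurs once. The product $Z(\mathfrak m)\times Z(\mathfrak n)$ contains $Z(\mathfrak m+\mathfrak n)$ once. It is irreducible if no segment of $\mathfrak m$ is linked to a segment of $\mathfrak n$.

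**(F2) Highest derivatives** [BZ], [Ze, §8]. Consider multisegments of characters. Let $\mathfrak m^-$ be obtained by deleting the last element of each segment. On the span of the $[Z(\mathfrak m)]$ with at most $s$ segments, define $T_s[Z(\mathfrak m)]$ to be $[Z(\mathfrak m^-)]$ if there are exactly $s$ segments, and $0$ otherwise. This is the $s$-th Bernstein–Zelevinsky derivative. The Leibniz rule gives $T_{s+s'}(xy)=T_s(x)T_{s'}(y)$.

**(F3) Zelevinsky involution** [Au], [MW]. There is an involutive ring automorphism $[Z(\mathfrak m)]\mapsto[Z(\mathfrak m^\#)]$, computed as follows. Choose a shortest segment with the largest end $e$. As long as possible, choose a shortest segment which precedes the last chosen one and ends one step earlier. If $t$ segments were chosen, output $[e-t+1,e]$, delete their last elements, and repeat.

**(F4) Cuspidal derivatives** [Ja], [Mi]; see also [LM1, §5]. Let $\rho$ be an irreducible cuspidal representation of $G_d$. Then $\rho^a$ is irreducible. Let $J_\rho^aX$ be the summand of $J_{ad,*}X$ whose first component has cuspidal support $a\rho$.

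For irreducible $\pi$, let $\varepsilon_\rho(\pi)$ be the largest $a$ with $J^a_\rho\pi\ne0$. For this $a$, we have $J^a_\rho\pi\cong\rho^a\otimes\pi'$, where $\pi'$ is irreducible and $\varepsilon_\rho(\pi')=0$. Define $\varepsilon^*_\rho$ similarly using the second component.

Let $\mathfrak m$ be supported on the $\rho_i=\rho\nu^i$, $i\in\mathbb Z$. Let $\mathcal B_i$ and $\mathcal E_i$ be the multisets of its segments beginning and ending at $i$. Write $\mathcal X\rightsquigarrow\mathcal Y$ if some injection $\mathcal X\to\mathcal Y$ sends each segment to one linked with it. Then:

- $\varepsilon_{\rho_i}(Z(\mathfrak m))=0$ if and only if $\mathcal B_i\rightsquigarrow\mathcal B_{i+1}$;
- $\varepsilon^*_{\rho_i}(Z(\mathfrak m))=0$ if and only if $\mathcal E_i\rightsquigarrow\mathcal E_{i-1}$;
- $\rho_i\times Z(\mathfrak m)$ is irreducible if and only if $\mathcal B_{i+1}\rightsquigarrow\mathcal B_i$ and $\mathcal E_{i-1}\rightsquigarrow\mathcal E_i$.

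**(F5) Intertwining operators** [LM2, §2], after [KKKO]. Let $R_{X,Y}:X\times Y\to Y\times X$ be the leading Laurent coefficient at $s=0$ of the standard operator $M_{X,Y}(s):X\nu^s\times Y\to Y\times X\nu^s$.

- (a) Suppose that $Y\subset X_1\times X_2$ and $Y'\subset X_2\times X_3$ satisfy $Y\times X_3\subset X_1\times Y'$. Then some $X'\subset X_2$ satisfies $Y\subset X_1\times X'$ and $X'\times X_3\subset Y'$.
- (b) A nonzero $E$ is □-irreducible (hence irreducible) if and only if $R_{E,E}$ is scalar. In that case $\tau\times E$ has irreducible socle for every irreducible $\tau$.
- (c) Suppose that $\sigma_1,\sigma_2$ are □-irreducible, that $\sigma$ embeds in $\sigma_1\times\sigma_2$ or $\sigma_2\times\sigma_1$, and that $\sigma\times\sigma_1$ is irreducible. Then $\sigma$ is □-irreducible.

**(F6) An obstruction** [LM2, Theorem 1.2]. Suppose that the segments of $\mathfrak m$ have distinct beginnings and distinct ends. Suppose that they include $[a_1,b_1],\dots,[a_p,b_p]$, with $p\ge4$, $b_1>\dots>b_p$, and
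$$a_{i+1}<a_i\le b_{i+1}+1\ \ (3\le i<p),\qquad a_3<a_1\le b_3+1,\qquad a_p<a_2<a_{p-1}.$$
Then $Z(\mathfrak m)$ is not □-irreducible.

**(F7) Type $A_4$.** An irreducible representation supported on four consecutive characters $\chi\nu,\dots,\chi\nu^4$ is □-irreducible. Indeed, these representations correspond to the dual canonical basis of type $A_4$ (see [LNT]). That basis equals the dual semicanonical basis [GLS, Theorem 1.2]. The preprojective algebra has finite representation type, so every component of its module varieties is the orbit closure of a rigid module. By [GLS, Theorem 1.1], the square of each basis element is therefore a basis element.

## 3. Proof of Theorem A

For irreducible $\tau$, put $D_\tau(\pi)=(\tau^\vee\otimes J_{n,k}\pi)_{G_n}$. This representation of $G_k$ has finite length and satisfies
$$\operatorname{Hom}(\pi,\tau\times\Sigma)=\operatorname{Hom}(D_\tau(\pi),\Sigma).$$
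Part 1 says that $D_\tau(\pi)$ is a quotient of a product of irreducible cuspidal representations.

**Lemma 3.1.** For irreducible cuspidal $\rho$, we have $D_{\rho^a}(\rho^{a+b})\cong\rho^b$.

*Proof.* By [BK], the Bernstein component of $\rho^c$ is equivalent to the module category of an affine Hecke algebra $H_c$ of type $GL_c$, compatibly with induction. The algebra $H_c$ is free of rank $(c!)^2$ over its centre $\mathbb C[X_1^{\pm1},\dots,X_c^{\pm1}]^{\mathfrak S_c}$.

The representation $\rho^c$ corresponds to a simple module of dimension $c!$ with central character $(x,\dots,x)$, where $x$ depends only on $\rho$. The corresponding maximal ideal $\mathfrak j_c$ of the centre is generated by the elements $p_j=\sum_i(X_i-x)^j$, $j\ge1$. By dimension, $H_c/\mathfrak j_cH_c$ is a matrix algebra. So a module killed by $\mathfrak j_c$ is a direct sum of copies of $\rho^c$.

For an $H_b$-module $E$, the element $p_j$ acts on $\rho^a\times E$ as $1\times p_j$. Hence the part of $\rho^a\times E$ killed by $\mathfrak j_{a+b}$ is $\rho^a\times E[\mathfrak j_b]$. It follows that the natural map
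$$\operatorname{Hom}(\rho^b,E)\to\operatorname{Hom}(\rho^{a+b},\rho^a\times E)$$
is bijective. Other Bernstein components contribute to neither side. ∎

### Proof of part 1

We use induction on $n$. For $n=0$ we have $D_\tau(\pi)=\pi$, and the claim is standard.

Let $n>0$ and assume $D_\tau(\pi)\ne0$. Choose $\rho$ with $a=\varepsilon_\rho(\tau)>0$. By (F4), $\tau\hookrightarrow\rho^a\times\tau'$ with $\tau'$ irreducible and $\varepsilon_\rho(\tau')=0$. Therefore $\varepsilon_\rho(\pi)=a+b$ for some $b\ge0$. Write $J_\rho^{a+b}\pi=\rho^{a+b}\otimes\pi'$, and put $Q=D_{\rho^a}(\pi)$.

We claim that $Q$ is a quotient of $\pi'\times\rho^b$. Transitivity of Jacquet functors and Lemma 3.1 give
$$J^b_\rho Q\cong D_{\rho^a}(\rho^{a+b})\otimes\pi'\cong\rho^b\otimes\pi'.$$
Second adjunction turns this isomorphism into a map $\pi'\times\rho^b\to Q$ whose cokernel $C$ satisfies $J^b_\rho C=0$. If $L$ were an irreducible quotient of $C$, then $\pi\hookrightarrow\rho^a\times L$. The geometric lemma would give $a+b\le a+\varepsilon_\rho(L)$, so $J^b_\rho L\ne0$. This is impossible, and hence $C=0$.

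We now have natural maps
$$\begin{aligned}
\operatorname{Hom}(\pi,\tau\times\Sigma)&\hookrightarrow\operatorname{Hom}(Q,\tau'\times\Sigma)\\
&\hookrightarrow\operatorname{Hom}(\pi'\times\rho^b,\tau'\times\Sigma)\\
&=\operatorname{Hom}\big(\rho^b\otimes\pi',J^b_\rho(\tau'\times\Sigma)\big)\\
&=\operatorname{Hom}\big(\rho^b\otimes D_{\tau'}(\pi'),J^b_\rho\Sigma\big)\\
&=\operatorname{Hom}\big(D_{\tau'}(\pi')\times\rho^b,\Sigma\big).
\end{aligned}$$
For the fourth line, note that $\varepsilon_\rho(\tau')=0$, so only one term of the geometric lemma survives. Thus $J^b_\rho(\tau'\times\Sigma)$ is obtained from $J^b_\rho\Sigma$ by applying $\tau'\times(-)$ in the second component. The induction hypothesis for $\tau'$ finishes the proof. ∎

### Proof of part 2

We have $\operatorname{Hom}(I,\sigma)=\operatorname{Hom}(\sigma^\vee,I^\vee)$, so the following lemma suffices.

**Lemma 3.2.** Let $\sigma$ be irreducible, let $I=\rho_1\times\dots\times\rho_t$ with $\rho_i$ irreducible cuspidal, and put $h=\dim\operatorname{Hom}(\sigma,I)$. Then $h^2\le\prod_\rho\beta_\rho(\sigma)!$. If all $\beta_\rho(\sigma)\le2$, then $h\le1$.

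*Proof.* Assume $h>0$. The representation $\rho_1\otimes\dots\otimes\rho_t$ occurs at least $h$ times in $J\sigma$, and exactly $\prod_\rho\beta_\rho(\sigma)!$ times in $JI$. Since $\sigma^{\oplus h}\subset I$, the first claim follows.

For the second claim, use induction on $t$. Put $\rho=\rho_1$ and $c=\varepsilon_\rho(\sigma)\in\{1,2\}$, and write $J^c_\rho\sigma=\rho^c\otimes\sigma'$.

If $c=1$, Frobenius reciprocity gives $\operatorname{Hom}(\sigma,I)=\operatorname{Hom}(\sigma',\rho_2\times\dots\times\rho_t)$.

If $c=2$, then $J^2_\rho I=\rho^2\otimes I'$, where $I'$ is the product with both copies of $\rho$ omitted. Nonzero maps out of $\sigma$ are injective and $J^2_\rho$ is exact. Hence $\operatorname{Hom}(\sigma,I)$ injects into $\operatorname{Hom}(\sigma',I')$. ∎

### Proof of part 3

By (F5b) and part 2, the following lemma suffices.

**Lemma 3.3.** Let $\sigma$ be an irreducible representation of $G_k$, with $k\le8$. Either $\sigma$ is □-irreducible, or $k=8$ and its support consists of five consecutive characters with multiplicities $1,2,2,2,1$.

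*Proof.* Use induction on $k$, and suppose that $\sigma=Z(\mathfrak m)$ is not □-irreducible. By (F1) and induction, its support cannot split into two mutually non-adjacent parts. So the support consists of $\rho\nu,\dots,\rho\nu^p$, with positive multiplicities $\beta_1,\dots,\beta_p$. Put $\beta_i=0$ for other $i$.

Suppose that $\beta_i\ge\beta_{i-1}+\beta_{i+1}$ for some $1\le i\le p$. Put $u=|\mathcal E_{i-1}|$ and $v=|\mathcal B_{i+1}|$. The singleton $[i,i]$ occurs in $\mathfrak m$ at least
$$\beta_i-(\beta_{i-1}-u)-(\beta_{i+1}-v)\ge u+v$$
times. Hence $\rho\nu^i\times\sigma$ is irreducible by (F4). Moreover,
$$|\mathcal B_i|+|\mathcal E_i|=2\beta_i-\beta_{i-1}-\beta_{i+1}+u+v>u+v,$$
so $|\mathcal B_i|>v$ or $|\mathcal E_i|>u$. By (F4), $\sigma$ embeds in $\rho\nu^i\times\sigma'$ or $\sigma'\times\rho\nu^i$ for some irreducible $\sigma'$. By induction $\sigma'$ is □-irreducible, and (F5c) gives a contradiction.

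Thus $\beta_i<\beta_{i-1}+\beta_{i+1}$ for $1\le i\le p$. This gives $\beta_2>\beta_1\ge1$ and $\beta_3>\beta_2-\beta_1\ge1$. Symmetrically, $\beta_{p-1},\beta_{p-2}\ge2$. Since $\sum\beta_i\ge5$ and $k\le8$, the representation $\rho$ is a character.

By (F7), $p\ge5$. If $p\ge6$, then $\sum\beta_i\ge10$. Hence $p=5$ and $\beta=(1,2,2,2,1)$. ∎

### Proof of part 4

Every product of irreducible representations embeds in a product of irreducible cuspidal ones. So let $\Sigma$ be such a cuspidal product, of degree at most $3$. Put $D=D_\tau(\pi)$, a quotient of some $I$ as in part 1. We must show that $\dim\operatorname{Hom}(D,\Sigma)\le1$. We may assume that $D\ne0$ and that $I$ and $\Sigma$ have the same support.

If the support has no repetitions, or if $\Sigma$ is irreducible, then $\dim\operatorname{Hom}(I,\Sigma)\le1$. The remaining support is $\{\chi,\chi,\chi'\}$, with $\chi'=\chi\nu^{\pm1}$.

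Let $\xi_1,\xi_2$ be the two factors of $\chi\times\chi'$. Both $I$ and $\Sigma$ have length two, with distinct factors $\chi\times\xi_1$ and $\chi\times\xi_2$. If $D$ has irreducible cosocle $L$, then $\dim\operatorname{Hom}(D,\Sigma)\le[\Sigma:L]=1$.

Otherwise $\pi\hookrightarrow\tau\times\chi\times\xi_i$ for both $i$. By Lemma 3.3 and (F5b), $\pi$ is the socle of each of these products. Choose an irreducible $\tau_1\subset\tau\times\chi$. Then $\pi\hookrightarrow\tau_1\times\xi_i$ for both $i$, so $\xi_1$ and $\xi_2$ are both quotients of $D_{\tau_1}(\pi)$. This contradicts part 1, because a principal series of $G_2$ has a unique irreducible quotient. ∎

## 4. Proof of Theorem B

Fix $r$. We introduce an auxiliary *level* $\ell$, with $1\le\ell\le2r$. Theorem B concerns level $r$. At level $\ell$, put
$$\mathfrak m_j=\sum_{i=1}^{2r}[i,\ w_j(i)+\ell-1]\qquad(0\le j\le\min(r,\ell)),$$
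$$\mathfrak a=\sum_{i=1}^{r}[i,\ i+\ell-1],\qquad\mathfrak b=\sum_{i=r+1}^{2r}[i,\ i+\ell-1].$$
Let $E_j=Z(\mathfrak m_j)$, $A=Z(\mathfrak a)$ and $B=Z(\mathfrak b)$, and define $\pi_{\lambda,k}$ as before. Any $Z(\cdots)$ involving an $\mathfrak m_j$ with $j>\ell$ is declared to be zero.

### 4.1. Composition factors

Fix $k$ and $\mathfrak c\in\{0,\mathfrak a,\mathfrak b\}$. For $\lambda$ contained in the rectangle $(k^r)$, put
$$Z_\lambda=[Z(\mathfrak c+\mathfrak m_{\lambda'_1}+\dots+\mathfrak m_{\lambda'_k})],\qquad P_\lambda=[Z(\mathfrak c)]\prod_{t=1}^k[E_{\lambda'_t}].$$
Take $s=2rk$ if $\mathfrak c=0$, and $s=2rk+r$ otherwise. By (F2), for $\ell\ge2$,
$$T_s\text{ takes }Z_\lambda,\ P_\lambda\text{ at level }\ell\text{ to }Z_\lambda,\ P_\lambda\text{ at level }\ell-1.\tag{1}$$
This includes the zero convention, because $\mathfrak m_j$ has fewer than $2r$ segments exactly when $j=\ell$.

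**Proposition 4.1.** There are integers $a_{\lambda\mu}\ge0$, independent of $\ell$, such that
$$P_\lambda=Z_\lambda+\sum_{\mu<\lambda}a_{\lambda\mu}Z_\mu.$$
Here $\mu\subset(k^r)$, and $<$ is the dominance order on partitions of the same size.

*Proof.* **Step 1: only the $Z_\mu$ occur.** Work at level $2r$, and put $x_{ij}=[Z([i,j+2r-1])]$ for $1\le i,j\le2r$. By (F1), the class of any factor of $P_\lambda$ is a polynomial in the $x_{ij}$. It is homogeneous of degree $p$ in each of the first $r$ rows and columns, and of degree $q$ in each of the others. Here $(p,q)$ is $(k,k)$, $(k+1,k)$ or $(k,k+1)$, according to $\mathfrak c$.

By the geometric lemma, the Jacquet functors removing $\nu^i$ on the left and $\nu^{j+2r-1}$ on the right act as the derivations
$$\partial_i=\sum_jx_{i+1,j}\frac{\partial}{\partial x_{ij}}\quad(i<2r),\qquad\partial^*_j=\sum_ix_{i,j-1}\frac{\partial}{\partial x_{ij}}\quad(j>1).$$
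Each involution $w_t$ is increasing on $\{1,\dots,r\}$ and on $\{r+1,\dots,2r\}$. By (F4), the classes of $E_t$, $A$ and $B$ are therefore killed by $\partial_i$ for $i\ne r$, and by $\partial^*_j$ for $j\ne r+1$. The same holds for $P_\lambda$ and, by exactness, for each of its factors.

These derivations are simple root operators for the row and column actions of $GL_r(\mathbb C)\times GL_r(\mathbb C)$. In view of the degrees, each factor transforms by $\det^p\otimes\det^q$ under both actions. By the Cauchy decomposition of $\mathbb C[x_{ij}]$, the space of such polynomials has dimension $\sum_\kappa\big(c^\kappa_{(p^r),(q^r)}\big)^2$.

For $p\ge k$, the Littlewood–Richardson rule gives the well-known formula (see [Ok])
$$s_{(p^r)}s_{(k^r)}=\sum_{\mu\subset(k^r)}s_{(p+\mu_1,\dots,p+\mu_r,\ k-\mu_r,\dots,k-\mu_1)}.$$
So the dimension equals the number of partitions $\mu\subset(k^r)$. The $Z_\mu$ are that many distinct irreducible classes, and they lie in this space because $Z_\mu$ occurs in $P_\mu$. By linear independence, the space contains no other irreducible class.

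Thus $P_\lambda=\sum_\mu a_{\lambda\mu}Z_\mu$ with $a_{\lambda\lambda}=1$. By (1), the same identity holds at every level.

**Step 2: one-sided triangularity.** For $0\le h<r$, exactly $\max(j-h,0)$ segments of $\mathfrak m_j$ contain $[r-h,r+\ell]$. By (F1), $a_{\lambda\mu}\ne0$ therefore implies
$$\sum_{i>h}\mu_i\ge\sum_{i>h}\lambda_i\qquad(0\le h<r).\tag{2}$$
Write $\mu\succeq\lambda$ for the partial order (2). It remains to show that $a_{\lambda\mu}\ne0$ also implies $|\mu|\le|\lambda|$.

**Step 3: the involution.** Work at level $r$. Algorithm (F3) gives $\mathfrak a^\#=\mathfrak a$, $\mathfrak b^\#=\mathfrak b$ and $\mathfrak m_j^\#=\mathfrak m_{r-j}$.

To check the last identity, let $j<r$; the case $j=r$ follows by involutivity. Divide $\mathfrak m_j$, in order of increasing beginnings, into blocks $C_1,C_2,C_3,C_4$ with $r-j,\ j,\ j,\ r-j$ segments. The algorithm runs through the following phases, in order.

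| Number of rounds | Blocks traversed | Length of each output |
|---|---|---|
| $j$ | $C_4,C_2$ | $r$ |
| $r-j$ | $C_4,C_3,C_1$ | $2r-j$ |
| $r-j$ | $C_2$ | $j$ |
| $j$ | $C_2,C_1$ | $r$ |

The outputs have consecutive decreasing ends, starting at $3r-1$. So they form $\mathfrak m_{r-j}$.

Let $\lambda^c$ be the complement of $\lambda$ in $(k^r)$. The involution sends $P_\lambda$ to $P_{\lambda^c}$. Hence it sends $Z_\mu$ to $Z_{g(\mu)}$ for some permutation $g$, and $a_{\lambda\mu}=a_{\lambda^c,g(\mu)}$.

Taking $\mu=\lambda$ gives $g(\lambda)\succeq\lambda^c$ for every $\lambda$. A permutation of a finite poset which moves every element weakly upward is the identity, so $g(\lambda)=\lambda^c$. Applying (2) to $a_{\lambda^c\mu^c}=a_{\lambda\mu}\ne0$ gives $|\mu^c|\ge|\lambda^c|$, as required. ∎

Taking $k=1$ shows that $A\times E_j$ and $B\times E_j$ are irreducible whenever $E_j\neq0$. Taking $k=2$, $\mathfrak c=0$ and $\lambda=\varnothing$ shows that $E_0$ is □-irreducible.

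**From now on $1\le\ell\le r$.**

### 4.2. Invertible intertwining operators

Call a pair $(X,Y)$ of nonzero representations *regular* if $R_{X,Y}$ is an isomorphism. The operators $M_{X,Y}(s)$ are functorial and multiplicative in each variable [LM2, Lemma 2.3], [Wa, §IV]. This has three consequences.

- If $X\times Y$ is irreducible, then $(X,Y)$ and $(Y,X)$ are regular.
- Regularity passes to products in either variable. For regular pairs we have $R_{X\times X',Y}=(R_{X,Y}\times1)(1\times R_{X',Y})$, and similarly in the second variable.
- Regularity passes to nonzero subquotients in either variable, and their operator is induced by $R_{X,Y}$. Indeed, for $X'\subset X$, the induced map $X'\times Y\to Y\times X'$ is an injection between representations of equal length. So it and the map on the quotients are isomorphisms.

**Lemma 4.2.** Let $E$ be □-irreducible and let $(X,E)$ be regular. Then $X'\mapsto E\times X'$ is an isomorphism between the lattices of subrepresentations of $X$ and $E\times X$.

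*Proof.* We adapt the argument of [KKKO]. Since induction is exact and faithful, only surjectivity needs proof.

Let $Y\subset E\times X$, and put $Y'=R_{X,E}^{-1}(Y)$. The operator $R_{E\times X,E}$ maps $Y\times E$ into $E\times Y$. It is a nonzero multiple of $1\times R_{X,E}$, so $Y\times E\subset E\times Y'$. By (F5a), some $X'\subset X$ satisfies $Y\subset E\times X'$ and $X'\times E\subset Y'$. Since $Y\cong Y'$, comparing lengths gives $Y=E\times X'$. ∎

**Lemma 4.3.** The pairs $(E_j,E_0)$ and $(E_j,E_1)$ are regular for $0\le j\le\ell$.

*Proof.* The pairs $(E_j,A)$ and $(E_j,B)$ are regular, so $(E_j,A\times B)$ is regular. It suffices to show that $E_0$ and $E_1$ are factors of $A\times B$. For $E_0$, this follows from $\mathfrak m_0=\mathfrak a+\mathfrak b$.

We have $\mathfrak m_1\le\mathfrak m_0$. By (F1), $E_1$ is a factor of $Z(\mathfrak a')\times Z(\mathfrak b')$ for some $\mathfrak a'\le\mathfrak a$ and $\mathfrak b'\le\mathfrak b$. In particular, $\mathfrak m_1\le\mathfrak a'+\mathfrak b'$.

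Suppose $(\mathfrak a',\mathfrak b')\ne(\mathfrak a,\mathfrak b)$. Then $\mathfrak a'+\mathfrak b'$ has a segment of length greater than $\ell$ which either ends before $r+\ell$ or begins after $r$. This segment must be contained in a segment of $\mathfrak m_1$. But the only segment of $\mathfrak m_1$ longer than $\ell$ is $[r,r+\ell]$, of length $\ell+1$. This is a contradiction. ∎

Each nonzero $\pi_{\lambda,k}$ is a subquotient of a product of the $E_j$. Lemmas 4.2 and 4.3 therefore give
$$E_0\times\pi_{\lambda,k}\cong\pi_{\lambda,k+1}.\tag{3}$$
Put $\omega=E_1$ and $L_\lambda=\pi_{\lambda,|\lambda|}$, with $L_\lambda=0$ if $\lambda$ has more than $\ell$ rows. Then $L_{(1^j)}\cong E_0^{j-1}\times E_j$ for $1\le j\le\ell$. For $\lambda$ with at most $\ell$ rows, Proposition 4.1 becomes
$$\prod_t[L_{(1^{\lambda'_t})}]=[L_\lambda]+\sum_{\mu<\lambda}a_{\lambda\mu}[L_\mu].\tag{4}$$

### 4.3. The symmetric group action

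The operator $R_{\omega,\omega}$ is invertible by Lemma 4.3. For generic $s$, the representation $\omega\nu^s\times\omega$ is irreducible, so the composite of the two opposite intertwining operators is scalar. Taking leading coefficients shows that $R_{\omega,\omega}^2$ is a nonzero scalar.

Rescale $R_{\omega,\omega}$ to an involution $R$. Choose the sign so that $R$ acts by $+1$ on the factor $L_{(2)}$, which occurs once in $\omega^2$.

Functoriality of $R_{\omega^2,\omega}$ with respect to the endomorphism $R$ of $\omega^2$ gives the braid relation
$$(R\times1)(1\times R)(R\times1)=(1\times R)(R\times1)(1\times R).$$
So $\mathfrak S_n$ acts on $\omega^n$, compatibly with the inclusions $\mathfrak S_a\times\mathfrak S_b\subset\mathfrak S_{a+b}$.

Let $S_\lambda$ be the multiplicity space of the irreducible $\mathfrak S_n$-module indexed by $\lambda\vdash n$, and let $f^\lambda$ be the dimension of that module. Then
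$$\omega^n\cong\bigoplus_{\lambda\vdash n}S_\lambda^{\oplus f^\lambda},\qquad S_\lambda\times S_\mu\cong\bigoplus_\kappa S_\kappa^{\oplus c^\kappa_{\lambda\mu}}.\tag{5}$$
In particular, $s_\lambda\mapsto[S_\lambda]$ is a ring homomorphism on symmetric functions. Put $\Lambda^j=S_{(1^j)}$.

**Lemma 4.4.** Every factor of $\Lambda^j$ is $L_{(1^j)}$. In particular, $\Lambda^{\ell+1}=0$.

*Proof.* For $j\le2$, this follows from (4) and the choice of sign. Let $j\ge3$ and $\Lambda^j\ne0$, and use induction. Both $\Lambda^{j-1}$ and $\Lambda^{j-2}$ are nonzero by (5). Since $\Lambda^j\subset\Lambda^{j-1}\times\omega$, equation (4) leaves only $L_{(1^j)}$ and $L_{(2,1^{j-2})}$ as possible factors.

Suppose the latter occurs. By (F1), $\Lambda^j\times\Lambda^{j-2}$ then has a factor $L_\mu$, where $\mu$ has three columns, of lengths $j-1,\ j-2,\ 1$. The identity $e_{j-1}^2=e_je_{j-2}+s_{(2^{j-1})}$ of symmetric functions shows that $L_\mu$ is also a factor of $\Lambda^{j-1}\times\Lambda^{j-1}$. By (4), all factors of that product have at most two columns. This is a contradiction. ∎

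Let $d$ be the largest integer with $\Lambda^d\ne0$, so $1\le d\le\ell$. Put $V=\mathbb C^d$ and $\delta=\Lambda^d$.

By (5), $S_\lambda=0$ if $\lambda$ has more than $d$ rows. By Schur–Weyl duality, the action on $\omega^n$ therefore factors through $\operatorname{End}_{GL(V)}(V^{\otimes n})$. Passing to direct sums and summands gives a $\mathbb C$-linear monoidal functor $\Phi$ on polynomial representations of $GL(V)$, with
$$\Phi(V)=\omega,\qquad\Phi(V_\lambda)\cong S_\lambda,\qquad\Phi(\det)\cong\delta.$$

**Lemma 4.5.** We have $d=\ell$. Moreover, $\delta\cong L_{(1^\ell)}$, and $\delta$ is □-irreducible.

*Proof.* Up to a nonzero scalar, $R_{\omega^d,\omega^d}$ is the permutation in $\mathfrak S_{2d}$ exchanging the two blocks. Its restriction $R_{\delta,\delta}$ is thus the image under $\Phi$ of an endomorphism of $\det\otimes\det$, and so is scalar. By (F5b), $\delta$ is □-irreducible.

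By Lemma 4.4, $\delta\cong E_0^{d-1}\times E_d$. Hence $E_d$ is □-irreducible.

Suppose $d<\ell$. Then $\mathfrak m_d$ contains $d+3$ segments with beginnings
$$r+d+1;\quad r;\quad r+d,\ r+d-1,\ \dots,\ r+1;\quad r-d$$
and respective ends
$$r+d+\ell;\quad r+d+\ell-1;\quad r+\ell-1,\ r+\ell-2,\ \dots,\ r+\ell-d;\quad r+\ell-d-1.$$
They satisfy the inequalities in (F6), a contradiction. ∎

### 4.4. Irreducibility of the $S_\lambda$

**Proposition 4.6.** For every $1\le\ell\le r$ and every $\lambda$, we have $S_\lambda\cong L_\lambda$.

*Proof.* Both sides vanish if $\lambda$ has more than $\ell$ rows. Otherwise we use induction, first on $\ell$, then on $n=|\lambda|$, and finally on the dominance order. For $\ell=1$, equation (4) says that $\omega^n=L_{(n)}$, which proves the claim. Let $\ell\ge2$.

**Step 1: any extra factor has exactly $\ell$ rows.** Let $j<\ell$. The multiplicity of $L_{(1^j)}$ in $\omega^j$ is the same at levels $\ell$ and $\ell-1$, by Proposition 4.1. At level $\ell-1$ it equals $1$, by induction and (5). Since $\Lambda^j\ne0$, Lemma 4.4 gives $\Lambda^j\cong L_{(1^j)}$. Lemmas 4.4 and 4.5 give the same conclusion for $j\ge\ell$.

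The dual Jacobi–Trudi identity now reads
$$[S_\lambda]=\det\big([L_{(1^{\lambda'_i-i+j})}]\big)_{i,j},$$
where entries with negative index are zero. By (1) and (F2), $T_{2rn}$ takes this class to the class of $S_\lambda$ at level $\ell-1$. By induction, that is the class of $L_\lambda$ at level $\ell-1$.

On the other hand, $s_\lambda$ equals $e_{\lambda'}$ plus a linear combination of the $e_{\mu'}$ with $\mu<\lambda$. By (4),
$$[S_\lambda]=[L_\lambda]+\sum_{\mu<\lambda}b_\mu[L_\mu].\tag{6}$$
Applying $T_{2rn}$ shows that $b_\mu=0$ unless $\mu$ has exactly $\ell$ rows.

**Step 2: a bound on Hom spaces.** Let $\mu\vdash n$ have exactly $\ell$ rows. We claim that
$$\dim\operatorname{Hom}(S_\mu,\omega^n)\le f^\mu,\qquad\dim\operatorname{Hom}(\omega^n,S_\mu)\le f^\mu.\tag{7}$$

The representation $W=V^*\otimes\det$ is polynomial. Coevaluation and evaluation give maps $c:\det\to W\otimes V$ and $e:V\otimes W\to\det$ such that
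$$z=(e\otimes1)(1\otimes c):V\otimes\det\to\det\otimes V$$
is an isomorphism. To a map $\varphi:S_\mu\to\omega^{n-1}\times\omega$, associate
$$\widehat\varphi=(1\times\Phi e)(\varphi\times1):S_\mu\times\Phi W\to\omega^{n-1}\times\delta.$$
This assignment is linear. It is injective, because
$$(\widehat\varphi\times1_\omega)(1\times\Phi c)=(1\times\Phi z)(\varphi\times1_\delta).$$

Since $\mu_\ell>0$, Pieri's rule gives $V_\mu\otimes W\cong\bigoplus_{\mu^-}V_{\mu^-}\otimes\det$, where $\mu^-$ runs over the partitions obtained by removing one box from $\mu$. By induction on $n$, the source and target of $\widehat\varphi$ are therefore
$$\bigoplus_{\mu^-}L_{\mu^-}\times\delta\qquad\text{and}\qquad\bigoplus_{\kappa\vdash n-1}(L_\kappa\times\delta)^{\oplus f^\kappa}.$$

For nonzero $L_\kappa$, the pair $(L_\kappa,\delta)$ is regular, since both members are subquotients of powers of $\omega$. By Lemmas 4.2 and 4.5, $L_\kappa\times\delta$ is irreducible. These products are pairwise non-isomorphic. So the space containing $\widehat\varphi$ has dimension $\sum_{\mu^-}f^{\mu^-}=f^\mu$.

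This proves the first inequality in (7). The second follows by reversing all arrows and using the analogous maps $W\otimes V\to\det$ and $\det\to V\otimes W$.

**Step 3: conclusion.** Suppose that $S_\lambda$ is reducible. Since $L_\lambda$ occurs only once in (6), $S_\lambda$ has an irreducible subrepresentation or quotient $L_\mu$ with $\mu<\lambda$. By Step 1, $\mu$ has exactly $\ell$ rows. By induction on dominance, $L_\mu\cong S_\mu$.

By (5), one of the two Hom spaces in (7) then has dimension at least $f^\mu+f^\lambda$. This is a contradiction. ∎

### 4.5. End of the proof

Take $\ell=r$. The functor $\Phi$ has semisimple source and takes distinct irreducibles to distinct irreducibles. It is therefore fully faithful.

Put $X=\pi_{\lambda,a}\times\pi_{\mu,b}$. By (3), (5) and Proposition 4.6, for sufficiently large $t$,
$$E_0^t\times X\ \cong\ E_0^{\,t+a+b-|\lambda|-|\mu|}\times L_\lambda\times L_\mu\ \cong\ \bigoplus_\kappa\pi_{\kappa,t+a+b}^{\oplus c^\kappa_{\lambda\mu}}.$$
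Applying Lemma 4.2 repeatedly shows that $X$ is semisimple. Every $\kappa$ that occurs satisfies $\kappa_1\le a+b$. So we can use (3) and cancel $[E_0]^t$ in the Grothendieck ring, which is a domain. This gives $[X]=\sum_\kappa c^\kappa_{\lambda\mu}[\pi_{\kappa,a+b}]$, and proves Theorem B. ∎

## 5. Proof of Corollary C

The upper bound follows from Theorem A(2).

**An explicit counterexample for a maximal Levi subgroup.** For $r=3$,
$$\begin{aligned}
\mathfrak m_0&=[1,3]+[2,4]+[3,5]+[4,6]+[5,7]+[6,8],\\
\mathfrak m_1&=[1,3]+[2,4]+[3,6]+[4,5]+[5,7]+[6,8],\\
\mathfrak m_2&=[1,3]+[2,6]+[3,7]+[4,4]+[5,5]+[6,8],\\
\mathfrak m_3&=[1,6]+[2,7]+[3,8].
\end{aligned}$$
Put $\sigma=Z(\mathfrak m_1+\mathfrak m_2)=\pi_{(2,1),2}$ and $\pi=Z(\mathfrak m_0+\mathfrak m_1+\mathfrak m_2+\mathfrak m_3)=\pi_{(3,2,1),4}$. Since $c^{(3,2,1)}_{(2,1),(2,1)}=2$, Theorem B gives
$$\dim\operatorname{Hom}_{G_{36}\times G_{36}}(J_{36,36}\,\pi,\ \sigma\otimes\sigma)=2.$$

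**Multiplying examples.** For tuples of the same length, with zero entries allowed,
$$m(\mathbf n+\mathbf n')\ge m(\mathbf n)\,m(\mathbf n').\tag{8}$$
Indeed, suppose that $\pi^{\oplus h}\subset\sigma_1\times\dots\times\sigma_t$ and $\pi'^{\oplus h'}\subset\sigma'_1\times\dots\times\sigma'_t$. Twist all the primed representations by one generic unramified character. By (F1), the products $\pi\times\pi'$ and $\sigma_i\times\sigma'_j\cong\sigma'_j\times\sigma_i$ are then irreducible. Hence
$$(\pi\times\pi')^{\oplus hh'}\subset(\sigma_1\times\sigma'_1)\times\dots\times(\sigma_t\times\sigma'_t).$$
Since $m\ge1$ always and $m(36,36)\ge2$, inequality (8) gives the lower bound.

**Five or more blocks.** The following example is elementary and may be known to experts. Let $\chi=\nu^0$ and $\chi'=\nu$ on $G_1$. Put $\xi_1=Z([0,1])\subset\chi\times\chi'$ and $\xi_2=Z([0,0]+[1,1])\subset\chi'\times\chi$.

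The representation $\chi\times\chi'\times\chi$ has length two. It contains the distinct irreducible representations $\xi_1\times\chi$ and $\chi\times\xi_2\cong\xi_2\times\chi$, so it is isomorphic to $(\xi_1\oplus\xi_2)\times\chi$. Using this twice gives
$$\chi\times\chi'\times\chi\times\chi'\times\chi\cong(\xi_1\oplus\xi_2)\times(\xi_1\oplus\xi_2)\times\chi.$$
The representation $\xi_1\times\xi_2\times\chi$ is irreducible by (F1) and (F4), and it occurs twice as a summand. Thus $m(1,1,1,1,1)\ge2$.

By (8), multiplicity one fails for every Levi subgroup with at least five blocks. Together with Theorem A(4), this proves the last assertion of Corollary C. ∎
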